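\documentclass[letterpaper,11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PB}{\mathsf{P}^1}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hc}{\hat h_{\mathrm{crit}}}
\newcommand{\ep}{\epsilon}

\title{Polynomial Height Bounds for Postcritically Finite Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f\in\overline{\QQ}(z)$ have degree $d\geq 2$ and not be a flexible Latt\`es map. We bound the height of $f$ by its critical height, with constants that are polynomial in $d$. If $0,1,\infty$ are preperiodic, then $h(f)\leq Cd^{11}(\hc(f)+d)$ for an effective absolute constant $C$. In particular, postcritically finite maps have height $O(d^{12})$. This gives polynomial forms of theorems of Ingram and of Benedetto, Ingram, Jones and Levy. The proof uses neither Thurston's nor McMullen's rigidity theorem. It takes place on the hyperbolic space attached to each place, where we estimate the min-invariant of Rumely and Jacobs by means of a Douady--Earle function built from the postcritical set.
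\end{abstract}

\section{Introduction}

This article compares the arithmetic size of a rational map with that of its critical orbits, uniformly in the degree. Let $f$ be a rational map of degree $d\geq 2$ over a number field $k$, with homogeneous lift $F$. We write $h(f)$ for the absolute logarithmic Weil height of the coefficient vector of $F$ in $\PP^{2d+1}$.

A conjugation invariant substitute for $h(f)$ comes from the min-invariant. For an Archimedean place $v$, let $R(F)$ be the mean of $\log\|F\|$ over the unit sphere of $\CC^2$. For a finite place, let $R(F)$ be the logarithm of the largest absolute value of a coefficient of $F$. Following Rumely \cite{Ru} and Jacobs \cite{Ja}, set
\[
m_v(f)=\inf_{\gamma\in \SL_2(\CC_v)}R(\gamma^{-1}F\gamma)-\frac1{2d}\log|\Res F|_v\ ,\qquad \hat h_R(f)=\sum_v n_v\, m_v(f)\ ,
\]
where $n_v=[k_v:\QQ_v]/[k:\QQ]$. The {\em critical height} is $\hc(f)=\sum_c\hat h_f(c)$, the sum of the canonical heights of the $2d-2$ critical points. It vanishes exactly when $f$ is postcritically finite (PCF).

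Recall that $f$ is a {\em flexible Latt\`es map} if it is the quotient, by a map of degree two, of a map $z\mapsto\alpha z+\beta$ of an elliptic curve with $\alpha\in\ZZ$. These maps are PCF and have unbounded height. Our main result says that all other maps obey a polynomial bound.

\begin{thm}\label{thm:main}
There is an effectively computable absolute constant $C$ with the following property. If $f\in\overline{\QQ}(z)$ has degree $d\geq2$ and is not a flexible Latt\`es map, then
\[
\hat h_R(f)\leq Cd^{10}\big(\hc(f)+d\big)\ .
\]
If moreover $0,1,\infty$ are preperiodic for $f$, as can always be arranged by conjugation, then
\[
h(f)\leq Cd^{11}\big(\hc(f)+d\big)\ .
\]
\end{thm}

\begin{cor}\label{cor:pcf}
Every PCF map of degree $d$ that is not a flexible Latt\`es map has a conjugate of height at most $Cd^{12}$. At most $\exp(d^{C}D^2)$ conjugacy classes of such maps contain a map defined over a number field of degree $\leq D$. Here $C$ is absolute and effective.
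\end{cor}

Silverman \cite{Si} conjectured that, away from the flexible Latt\`es maps, $\hc$ is commensurate with an ample height on the moduli space $\mathcal M_d$. Benedetto, Ingram, Jones and Levy \cite{BIJL} proved that the PCF maps have bounded height, and Ingram \cite{In2} proved the full conjecture. Both arguments bound the heights of multipliers and then return to $\mathcal M_d$ through McMullen's theorem \cite{Mc}. The number of periods needed there comes from Noetherianity, and no estimate in terms of $d$ results.

Explicit bounds were known for quadratic maps \cite{BIJL} and for polynomials \cite{In1}; see also \cite{Hu}. Gauthier, Okuyama and Vigny \cite{GOV} gave a version of Ingram's theorem whose multiplicative constants are expressed through bifurcation currents. For covers branched over three points, polynomial height bounds are due to Javanpeykar \cite{Jav}. To our knowledge, Theorem~\ref{thm:main} is the first polynomial bound for rational maps of all degrees.

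We have not computed $C$, and we do not expect the exponents to be optimal. The Chebyshev polynomials $2^{d-1}z^d+\cdots$ show that the bound for $h(f)$ must grow at least linearly.

Jacobs \cite{Ja} asks whether $\hat h_R$ is comparable to a Weil height. The following by-product of the proof shows that it is, since the least height of a conjugate is commensurate with an ample height on $\mathcal M_d$ \cite[Lemma 6.32]{Si}. Related comparisons of resultants and heights appear in \cite{Yap}.

\begin{prop}\label{prop:weil}
Every $f\in\overline{\QQ}(z)$ of degree $d\geq 2$ satisfies $\hat h_R(f)\leq h(f)+C\log d$. If $0,1,\infty$ are preperiodic, then $h(f)\leq Cd\,(\hat h_R(f)+d)$. Here $C$ is absolute.
\end{prop}

We now describe the proof. If $\cC$ is the critical divisor, the measure $\sum_{i\geq1}d^{-i}f^i_*\cC$ has mass two. Its Douady--Earle function $\Psi$ is a convex function on hyperbolic space. We show that averaging $\Psi$ over the preimages of a point raises it by the Lyapunov exponent, up to a small error.

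If the exponent is small compared with the min-invariant, then the preimages of a near minimum of $\Psi$ lie along a geodesic, and the first few points of each critical orbit gather at its two ends. Any self-map $\phi$ of a set with two elements satisfies $\phi^3=\phi$. So $f^2(c)$ and $f^4(c)$ lie at the same end, whichever place we consider. For a map of large height this contradicts the product formula, unless $f^2(c)=f^4(c)$ for every critical point $c$. Those maps are treated by a second argument, which isolates the Latt\`es maps.

Several earlier ideas enter. Luo \cite{Luo} and Favre and Rivera-Letelier \cite{FRL2} showed that, in residue characteristic zero, a map with no repelling classical cycle has its Julia set in a segment. Section~\ref{sect:open} can be read as a quantitative form of this that holds at every place. Degeneration to non-Archimedean limits \cite{Luo,FG,GY} gives uniform estimates in a fixed degree by compactness; we avoid limits in order to control the dependence on $d$. Our measure is a variant of Thurston's orbifold \cite{DH}, and divisors of the same shape are used in the study of varieties with a polarized endomorphism. The close pairs of Section~\ref{sect:closed} are a metric form of Levy cycles.

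Section~\ref{sect:bg} fixes notation and relates the min-invariant to an energy. Section~\ref{sect:pre} constructs preimages in hyperbolic space. The two local inequalities are proved in Sections~\ref{sect:open} and~\ref{sect:closed}, and are summed over all places in Section~\ref{sect:global}.

\section{Background and Notation}\label{sect:bg}

\subsection{Fundamental Objects}

We enlarge $k$ whenever necessary, and normalize $F$ so that $\Res F=1$. Until Section~\ref{sect:global} we work at one place $v$, which is dropped from the notation.

If $v$ is Archimedean, let $K=\CC$. Otherwise let $K$ be a complete, algebraically closed extension of $\CC_v$ with value group $\RR_{>0}$ and uncountable residue field. This extension does not change $m_v(f)$, because the minimum is attained on a tree spanned by algebraic points \cite[Theorem 1.1]{Ru}. We write $\PB$ for the Riemann sphere or the Berkovich line over $K$. The norm $\|\cdot\|$ of a tuple is the Euclidean norm or the maximum norm, respectively. Put
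\[
(\kappa,\ep_v)=\begin{cases}(\tfrac12,\ \log 2d)\ , & v\mid\infty\\[2pt] (0,\ \max_{1\leq n\leq d}\log|n|^{-1})\ , & v\nmid\infty\ .\end{cases}
\]
Then $\sum_v n_v\ep_v=\log 2d+\log\operatorname{lcm}(1,\dots,d)=O(d)$.

{\em All implied constants are absolute and effective.} In particular, $O(\kappa)$ vanishes at a finite place. The letter $\ep$ denotes any positive number with $\ep\geq\ep_v$. Positivity lets us choose points within $\ep$ of an infimum. The statements of Theorems~\ref{thm:open} and~\ref{thm:closed} involve no such choices, so they also hold for $\ep=\ep_v$.

Let $\mu$ be the equilibrium measure of $f$ on $\PB$, and let $G(Z)=\lim d^{-n}\log\|F^n(Z)\|$. For $z,w\in\PP^1(K)$ with lifts $Z,W\in K^2$, the Arakelov--Green function is
\[
g(z,w)=-\log|Z\wedge W|+G(Z)+G(W)\ .
\]
It extends to $\PB\times\PB$, and bilinearly to divisors and measures. We use three standard facts \cite{BR,De,FRL1}:
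\begin{itemize}
\item $g(z,\mu)=0$ for all $z$, and $f_*\mu=\mu$;
\item $g(f(z),w)=g(z,f^*w)$;
\item $g$ is positive semidefinite on signed measures with continuous potentials.
\end{itemize}
If $\alpha$ is a divisor or a measure, $\alpha\setminus z$ denotes $\alpha$ with its mass at $z$ removed.

Choose lifts $Z_c$ of the critical points with $\det DF(Z)=d\prod_c Z\wedge Z_c$, and set
\[
L=\sum_cG(Z_c)\ ,\qquad E=\max(L,0)+\ep\ .
\]
Sums over $c$ count multiplicity. By DeMarco's formula \cite{De}, $L$ is the Lyapunov exponent, although we use only its definition. Since $\sum_vn_vG_v(Z)=\hat h_f(z)$, the product formula gives, for distinct algebraic points $z,w$,
\begin{equation}\label{eq:product}
\sum_vn_v\,g_v(z,w)=\hat h_f(z)+\hat h_f(w)\ ,\qquad \sum_vn_vL_v=\hc(f)\ .
\end{equation}

\subsection{Hyperbolic Space}

Let $\hh$ be the quotient of $\SL_2(K)$ by the stabilizer of $\|\cdot\|$, with its hyperbolic metric $\rho$ and base point $y_0$. It is real hyperbolic $3$-space, or the real tree of type II points of $\PB$. A point $y=\gamma y_0$ carries the norm $\|Z\|_y=\|\gamma^{-1}Z\|$. It also carries a probability measure $\omega_y$ on $\PB$, which is the image under $\gamma$ of the Fubini--Study measure, or the Dirac mass at $y$.

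In upper half space coordinates $(a,s)$, with $a\in K$ and $s>0$, we have $y_0=(0,1)$ and
\begin{equation}\label{eq:coords}
\begin{gathered}
\|(z,1)\|_{(a,s)}=\frac{\|(z-a,s)\|}{\sqrt s}\ ,\qquad \|(1,0)\|_{(a,s)}=\frac1{\sqrt s}\ ,\\
\rho(y_0,(a,s))=\log\frac{\|(1,a,s)\|^2}{s}+O(\kappa)\ .
\end{gathered}
\end{equation}
At a finite place, $(a,s)$ is the point of the disc $|z-a|\leq s$.

For $z\in\PP^1(K)$ define
\[
b_z(y)=\log\|Z\|_y-G(Z)\ .
\]
This is one half of a Busemann function, so it is convex and $\frac12$-Lipschitz in $y$. It extends continuously to $z\in\PB$ with the same two properties. By (\ref{eq:coords}), for any segment of $\hh$ parametrized by arc length $t$ and any $z\in\PP^1(K)$, there is a point $t_z$ of the segment with
\begin{equation}\label{eq:segment}
b_z(t)=\tfrac12|t-t_z|+\text{const}+O(\kappa)\ .
\end{equation}

The chordal distance seen from $y$ is $\exp(-\langle z,w\rangle_y)$, where
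\begin{equation}\label{eq:chordal}
\langle z,w\rangle_y=-\log\frac{|Z\wedge W|}{\|Z\|_y\|W\|_y}=g(z,w)+b_z(y)+b_w(y)\geq0\ .
\end{equation}
One has $\int\langle z,w\rangle_y\,d\omega_y(w)=\kappa$ for every $z$. For $x,p\in\hh$ we also use the Gromov product
\[
(z|x)_p=b_z(p)-b_z(x)+\tfrac12\rho(p,x)\geq 0\ ,
\]
which is $1$-Lipschitz in $x$.

Finally, the derivative of $f$ at $z$, from the chordal metric of $x$ to that of $y$, has norm $|\det DF(Z)/d|\cdot\|Z\|_x^2/\|F(Z)\|_y^2$. Its logarithm is therefore
\begin{equation}\label{eq:derivative}
\log\|f'(z)\|_{x,y}=L-g(z,\cC)+2b_z(x)-2b_{f(z)}(y)\ .
\end{equation}

\subsection{The Min-Invariant as an Energy}

Define
\[
\psi(y)=2\int b_z(y)\,d\mu(z)\ ,\qquad I=\inf_{\hh}\psi\ .
\]
The function $\psi$ is convex and $1$-Lipschitz. Over $\CC$ it is, up to normalization, the Douady--Earle function of $\mu$ \cite{DE}, which appears in \cite{Ja} as the limit of the rescaled functions $R_{F^n}$. Integrating (\ref{eq:chordal}) gives
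\begin{equation}\label{eq:u}
\begin{aligned}
u_y(z)&:=\int\langle z,w\rangle_y\,d\mu(w)=b_z(y)+\tfrac12\psi(y)\geq0\ ,\qquad \int u_y\,d\omega_y=\kappa\ ,\\
g_z(y)&:=g(z,\omega_y)=\tfrac12\psi(y)-b_z(y)=\psi(y)-u_y(z)\ .
\end{aligned}
\end{equation}
Hence $g(\omega_y,\omega_y)=\psi(y)-\kappa$, so that $I\geq\kappa$, and
\begin{equation}\label{eq:green}
g(z,w)=\langle z,w\rangle_y+\psi(y)-u_y(z)-u_y(w)\ .
\end{equation}

\begin{prop}\label{prop:energy}
The following estimates hold.
\begin{enumerate}
\item[a)] $\frac d{24}I-d\kappa\leq m_v(f)\leq\frac{3d}2I$.
\item[b)] If $\|F\|$ is the largest absolute value of a coefficient, then $\log\|F\|\leq O(d\,\psi(y_0))$.
\item[c)] For all $y,z,w$ we have $u_y(z)=O(d\,\psi(y))$, $g(z,w)\geq-O(dI)$ and $g_z(y)\geq -O(dI)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y=\gamma y_0$ and $\omega=\omega_y$. By (\ref{eq:u}),
\[
R(\gamma^{-1}F\gamma)=\int\big(b_{f(z)}(y)-d\,b_z(y)\big)\,d\omega(z)=\frac{d+1}2\psi(y)-g(\omega,f^*\omega)-d\kappa\ .
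\]
Since $g(f^*\omega,f^*\omega)=d\,g(\omega,\omega)$, the Cauchy--Schwarz inequality gives $|g(\omega,f^*\omega)|\leq\sqrt d\,\psi(y)$. This proves (a), as $(\sqrt d-1)^2\geq d/12$ and $(\sqrt d+1)^2\leq 3d$.

Factoring the two components of $F$ into linear forms gives $\log\|F\|\leq R(F)+O(d\kappa)$. Since $\psi\geq\kappa$, (b) follows.

For (c) we may conjugate so that $y=y_0$. For a unit vector $Z$, the Sylvester matrix gives
\[
1=|\Res F|\leq e^{O(d^2\kappa)}\|F\|^{2d-1}\|F(Z)\|\ .
\]
Thus $\log\|F(Z)\|\geq-O(d^2\psi(y))$, and summing a geometric series gives $G(Z)\geq-O(d\,\psi(y))$. This bounds $u_y(z)=\frac12\psi(y)-G(Z)$. The bound for $g$ now follows from (\ref{eq:green}) by taking the infimum over $y$. The bound for $g_z$ follows by integration.
\end{proof}

\section{Preimages in Hyperbolic Space}\label{sect:pre}

\subsection{Pulling Back a Point}

At a finite place, a point of $\hh$ has $d$ preimages under $f$. The next theorem records their properties and provides a substitute over $\CC$.

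\begin{thm}\label{thm:pre}
To each $y\in\hh$ one can assign points $x_1,\dots,x_d\in\hh$ so that the operator $\cA\phi(y)=\frac1d\sum_i\phi(x_i)$ satisfies
\begin{enumerate}
\item[a)] $\cA g_z=\frac1d\,g_{f(z)}+O(\ep)$ for all $z\in\PB$;
\item[b)] $\cA\psi=\psi+L-\frac1d\sum_cg_{f(c)}+O(\ep)$.
\end{enumerate}
Moreover, $\log\|F(Z)\|_y-\sum_i\log\|Z\|_{x_i}$ is independent of $Z\in K^2\setminus\{0\}$ up to $O(d\ep)$.
\end{thm}

We fix such an assignment and call the $x_i$ the {\em preimages} of $y$. Iterating, $y$ has $d^n$ preimages of level $n$, counted with multiplicity, and $\cA^n\phi(y)$ is the mean of $\phi$ over them.

\begin{lemma}\label{lem:branches}
Given $y\in\hh$, there are $x_1,\dots,x_d\in\hh$ and a point $w\in\PP^1(K)$, with distinct preimages $z_1,\dots,z_d$, such that
\begin{enumerate}
\item[i)] $u_y(w)=O(\ep)$, and $\langle w,f(c)\rangle_y=O(\ep)$ for each critical point $c$;
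\item[ii)] $\langle f(z),w\rangle_y=\sum_i\langle z,z_i\rangle_{x_i}+O(d\ep)$ for all $z\in\PB$;
\item[iii)] $\log\|f'(z_i)\|_{x_i,y}=O(\ep)$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $K=\CC$, and put $\eta=1/(2d)$. The points within chordal distance $\eta$ of a critical value have $\omega_y$-measure at most $2d\eta^2\leq\frac14$. By (\ref{eq:u}), the set $\{u_y>2\}$ has measure at most $\frac14$. Any $w$ outside these two sets satisfies (i).

Choose a coordinate on the target with $y=(0,1)$ and $w=0$, and one on the source with $f(\infty)=\infty$. On $\{|\zeta|<\eta\}$ the map $f$ has $d$ univalent inverse branches $h_i$, with disjoint images in $\CC$. Set
\[
z_i=h_i(0)\ ,\qquad s_i=|h_i'(0)|\ ,\qquad x_i=(z_i,s_i)\ .
\]
Then $\|f'(z_i)\|_{x_i,y}=1$. Also $\langle z,z_i\rangle_{x_i}=\log^+(s_i/|z-z_i|)+O(1)$ and $\langle f(z),w\rangle_y=\log^+|1/f(z)|+O(1)$.

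Let $W_i$ be the image under $h_i$ of $\{|\zeta|<\eta/2\}$. If $z\notin W_i$, then Koebe's quarter theorem gives $|z-z_i|\geq\eta s_i/8$, so $\langle z,z_i\rangle_{x_i}=O(\ep)$. If $z\in W_i$, then Koebe's distortion theorem gives $\langle z,z_i\rangle_{x_i}=\langle f(z),w\rangle_y+O(1)$. If $z$ lies in no $W_i$, then $\langle f(z),w\rangle_y=O(\ep)$. This proves (ii).

Now let $v$ be finite, and let $T$ be the convex hull of $f^{-1}(y)$ in $\PB$. The image $f(T)$ is a finite union of segments. Since the residue field is uncountable, there is a residue class $B$ at $y$ that misses $f(T)$ and the critical values and has $\mu(B)=0$. Any classical $w\in B$ satisfies (i), with both quantities zero.

A component $W$ of $f^{-1}(B)$ misses $T$ and has its boundary in $T$, so it is an open disc. Let $x_i$ be the boundary point of the component containing $z_i$. In coordinates making $W$ and $B$ the open unit disc, with $w=0$, we have $|f(z)|=\prod_{z_i\in W}|z-z_i|$ on $W$. Outside $f^{-1}(B)$ both sides of (ii) vanish. So (ii) holds with no error.

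Write $f=\sum a_nz^n$ on $W$. Then $|a_n|\leq 1$ for all $n$, and $|a_\ell|=1$, where $\ell\leq d$ is the degree of $f$ on $W$. As $f'$ has no zero in $W$, its absolute value there is the constant $\max|na_n|$, which lies between $|\ell|$ and $1$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pre}]
Insert (\ref{eq:chordal}) in (ii), and use $g(f(z),w)=\sum_ig(z,z_i)$. We find that $b_{f(z)}(y)-\sum_ib_z(x_i)$ is independent of $z$ up to $O(d\ep)$. This is the last assertion of the theorem. Integration against $\mu$ identifies the constant as $\frac12\psi(y)-\frac12\sum_i\psi(x_i)$, which gives (a).

Integrating (ii) itself against $\mu$ gives $\sum_iu_{x_i}(z_i)=u_y(w)+O(d\ep)=O(d\ep)$. Now sum (\ref{eq:derivative}) over the $z_i$, and use (i), (iii) and (\ref{eq:u}). The result is
\[
dL-g(w,f_*\cC)-\sum_i\psi(x_i)+d\,\psi(y)=O(d\ep)\ .
\]
By (\ref{eq:green}) and (i), $g(w,f(c))=g_{f(c)}(y)+O(\ep)$ for each $c$. This gives (b).
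\end{proof}

The potential of $\mu$ is controlled by the position of the preimages, as follows.

\begin{cor}\label{cor:u}
For $p,y\in\hh$, $z\in\PP^1(K)$ and $n\geq1$,
\[
u_p(z)\leq d^{-n}\sum_x(z|x)_p+d^{-n}u_y(f^n(z))+O(\ep)\ ,
\]
where $x$ runs over the preimages of $y$ of level $n$.
\end{cor}

\begin{proof}
By (\ref{eq:u}), $u_p(z)=b_z(p)-\int b_w(p)\,d\omega_p(w)+\kappa$. Since $b_w(p)\geq b_w(x)-\frac12\rho(p,x)$, we get
\[
u_p(z)\leq(z|x)_p+\int\big(g_w(x)-g_z(x)\big)\,d\omega_p(w)+\kappa\ .
\]
Now average over $x$. Iterating Theorem~\ref{thm:pre}(a) gives $\cA^ng_w=d^{-n}g_{f^n(w)}+O(\ep)$, because the errors decay geometrically. Finally, $g_{f^n(w)}(y)-g_{f^n(z)}(y)\leq u_y(f^n(z))$ by (\ref{eq:u}).
\end{proof}

\subsection{The Postcritical Douady--Earle Function}

For $r\geq0$ let $\nu_r=\sum_{i=1}^rd^{-i}f^i_*\cC$. This measure has mass $2-2d^{-r}$. Define the convex function
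\[
\Psi_r=\psi-\int g_z\,d\nu_r(z)=d^{-r}\psi+\int b_z\,d\nu_r(z)\ .
\]

\begin{prop}\label{prop:drift}
We have
\[
\cA\Psi_r=\Psi_{r+1}+L+O(\ep)\ ,\qquad \cA^r\psi=\Psi_r+rL+O(r\ep)\ .
\]
Moreover $\Psi_r\leq\psi+O(dI)$ and $L\geq-O(\ep)$.
\end{prop}

\begin{proof}
The first formula follows from Theorem~\ref{thm:pre} and the identity $\nu_1+\frac1df_*\nu_r=\nu_{r+1}$. The second follows by induction. The bound on $\Psi_r$ comes from Proposition~\ref{prop:energy}(c). As $\cA^r\psi\geq0$, dividing the second formula by $r$ and letting $r\to\infty$ gives the bound on $L$.
\end{proof}

\section{Critical Orbits with $f^2(c)\neq f^4(c)$}\label{sect:open}

In this section we prove the first of the two local inequalities.

\begin{thm}\label{thm:open}
If $c$ is a critical point with $f^2(c)\neq f^4(c)$, then
\[
I\leq2\,g\big(f^2(c),f^4(c)\big)+O(d^9E)\ .
\]
\end{thm}

Write $z_i=f^i(c)$. We fix integers $n\geq1$ and $r\geq n+2$, to be chosen at the end; implied constants do not depend on them. Put
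\[
\Psi=\Psi_r\ ,\qquad\Psi^*=\inf\Psi\ ,\qquad E'=E+d^{1-r}I\ .
\]

\begin{lemma}\label{lem:base}
The infimum $\Psi^*$ is finite, and $\cA\Psi\leq\Psi+O(E')$. There is a point $o\in\hh$ with $\Psi(o)-\Psi^*=O(rE')$ and $\sup u_o=O(dI+rE)$.
\end{lemma}

\begin{proof}
Finiteness follows from Proposition~\ref{prop:drift} and $\cA^r\psi\geq0$. By Proposition~\ref{prop:energy}(c), $\Psi_{r+1}\leq\Psi_r+O(d^{1-r}I)$, which gives the bound on $\cA\Psi$.

Choose $y$ with $\Psi(y)\leq\Psi^*+\ep$. Since $\Psi^*\leq O(dI)$, Proposition~\ref{prop:drift} gives
\[
\cA^r(\Psi-\Psi^*)(y)=O(rE')\ ,\qquad\cA^r\psi(y)=O(dI+rE)\ .
\]
Both $\Psi-\Psi^*$ and $\psi$ are nonnegative. So some preimage $o$ of $y$ of level $r$ satisfies both bounds, with the constants doubled. Finally, $u_o(z)=\psi(o)-g_z(o)\leq\psi(o)+O(dI)$.
\end{proof}

Let $X_i$ be the set of preimages of $o$ of level $i$.

\begin{lemma}\label{lem:sameend}
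The oscillation of $b_{z_2}-b_{z_4}$ on $X_n$ is $O(rd^{n+7}E')$.
\end{lemma}

\begin{proof}
Let $X=X_n\cup X_{n+1}\cup X_{n+2}$. For $i\leq r$, Lemma~\ref{lem:base} shows that the mean of $\Psi-\Psi^*$ over the preimages of level $i$ is $O(rE')$. Hence $\Psi-\Psi^*=O(rd^{n+2}E')$ on $X$.

Let $z$ be one of $z_1,z_2,z_3$. Then $\nu_r(z)\geq d^{-3}$, so $\Psi-d^{-3}b_z$ is convex. If $x,x'\in X$ have midpoint $q$, it follows that
\[
b_z(x)+b_z(x')-2b_z(q)\leq d^3\big(\Psi(x)+\Psi(x')-2\Psi^*\big)\ .
\]
By (\ref{eq:segment}), the left side equals $\frac12\rho(x,x')-|b_z(x)-b_z(x')|+O(\kappa)$. Therefore, for some $\delta=O(rd^{n+5}E')$ with $\delta\geq\ep$,
\begin{equation}\label{eq:rough}
\tfrac12\rho(x,x')-\delta\leq|b_z(x)-b_z(x')|\leq\tfrac12\rho(x,x')\qquad(x,x'\in X)\ .
\end{equation}

Choose $a,a'\in X$ at maximal distance. After exchanging them if necessary, $b_{z_i}(a')\geq b_{z_i}(a)$ for two of the indices $i=1,2,3$. For such an index and any $x\in X$,
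\[
b_{z_i}(x)\geq b_{z_i}(a')-\tfrac12\rho(a,a')\geq b_{z_i}(a)-\delta\ .
\]
With (\ref{eq:rough}) this gives $b_{z_i}(x)=b_{z_i}(a)+\frac12\rho(a,x)+O(\delta)$. So there are indices $1\leq i<j\leq3$ for which $b_{z_i}-b_{z_j}$ has oscillation $O(\delta)$ on $X$.

By Theorem~\ref{thm:pre}(a),
\[
b_{f(z)}-b_{f(z')}=d\,\cA(b_z-b_{z'})+O(d\ep)\ .
\]
Hence $b_{z_{i+1}}-b_{z_{j+1}}$ has oscillation $O(d\delta)$ on $X_n\cup X_{n+1}$, and $b_{z_{i+2}}-b_{z_{j+2}}$ has oscillation $O(d^2\delta)$ on $X_n$. If $(i,j)=(1,3)$, this controls the pair $(z_2,z_4)$ directly. If $(i,j)$ is $(1,2)$ or $(2,3)$, it controls both $(z_2,z_3)$ and $(z_3,z_4)$, and we add the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Choose $p$ on the geodesic joining $z_2$ to $z_4$ so that $b_{z_2}-b_{z_4}$ takes the same value at $p$ as at some point of $X_n$. Use coordinates with $z_2=0$, $z_4=\infty$ and $p=(0,1)$. For $x=(a,s)$, formulas (\ref{eq:coords}) give
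\begin{gather*}
(b_{z_2}-b_{z_4})(x)-(b_{z_2}-b_{z_4})(p)=\log\|(a,s)\|\ ,\\
(z_2|x)_p+(z_4|x)_p=\big|\log\|(a,s)\|\big|+O(\kappa)\ .
\end{gather*}
By Lemma~\ref{lem:sameend}, both Gromov products are $O(rd^{n+7}E')$ for $x\in X_n$. We apply (\ref{eq:green}) at $p$, then Corollary~\ref{cor:u} with $y=o$, and then Lemma~\ref{lem:base}. This yields
\[
g(z_2,z_4)\geq I-u_p(z_2)-u_p(z_4)\geq I-O(d^{1-n}I)-O\big(rd^{n+7}(E+d^{1-r}I)\big)\ .
\]
Take $n$ minimal so that the first error term is at most $I/4$. Then $n=O(1)$ and $d^n=O(d^2)$. The remaining multiple of $I$ is $O(rd^{10-r}I)$, which is at most $I/4$ for all $d\geq 2$ once $r$ is a large enough absolute constant. The theorem follows.
\end{proof}

\section{Case Study: $f^2(c)=f^4(c)$ for all $c$}\label{sect:closed}

Throughout this section every critical point satisfies $f^2(c)=f^4(c)$. Then the postcritical set $P=\{f^i(c):i\geq1\}$ is finite. The set $f(P)$ has at most $4d$ points, all fixed by $f^2$. The measure
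\[
\nu=\lim_{r\to\infty}\nu_r=\frac{f_*\cC}{d}+\frac{d\,f^2_*\cC+f^3_*\cC}{d^3-d}
\]
has support $P$ and mass $2$. Its values lie in $N^{-1}\ZZ$, where $N=d^3-d$.

Put $\chi(z)=1-\nu(z)$. Since $d^r\nu_r$ is the branch divisor of $f^r$, we have $\chi(z)=\lim d^{-r}\#f^{-r}(z)$, where preimages are counted without multiplicity. Hence $\chi\geq0$, and for every $p$,
\begin{equation}\label{eq:balance}
\sum_{x\in f^{-1}(p)}\big(\chi(x)-\deg_x(f)\,\chi(p)\big)=0\ .
\end{equation}
The finite set $\{\chi=0\}$ contains its preimage, so it is totally invariant. We call a point $z$ {\em ordinary} if it is preperiodic and $\chi(z)>0$. The image of an ordinary point is ordinary.

Let $\Lambda$ be the set of multipliers of $f^2$ at the ordinary points of $f(P)$. Every cycle of a complex PCF map is repelling or superattracting \cite[Corollary 14.5]{Mi}, so $1\notin\Lambda$. Finally, set
\[
\Psi=\int b_z\,d\nu(z)\ ,\qquad\Delta=d^4E\ .
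\]

\begin{thm}\label{thm:closed}
With this notation, the following hold.
\begin{enumerate}
\item[a)] $\log^+|\lambda|=O(\Delta)$ for every $\lambda\in\Lambda$.
\item[b)] If $x\notin P$ is preperiodic, then $I\leq g(x,\nu)+\Psi(y)+O(\Delta)$ for every $y\in\hh$.
\item[c)] Let $p=f(x)$ and $\ell=\deg_x(f)$. If $\chi(x)>\ell\chi(p)$, then
\[
\frac IN\leq g(x,\nu\setminus x)-g(p,\nu\setminus p)+\chi(p)\,g(x,f^*p\setminus x)+2\sum_{\lambda\in\Lambda}\log^+\frac1{|\lambda-1|}+O(\Delta)\ .
\]
\end{enumerate}
\end{thm}

\subsection{Adapted Coordinates}

Letting $r\to\infty$ in Proposition~\ref{prop:drift} gives $\cA\Psi=\Psi+L+O(\ep)$.

A finitely supported measure with no atom above half its mass is a nonnegative combination of measures $\delta_p+\delta_{p'}$ with $p\neq p'$. By (\ref{eq:chordal}), each $b_p+b_{p'}$ is bounded below. This applies to $\nu$ and to $\nu+\chi(z)\delta_z$. So $\Psi^*=\inf\Psi$ is finite, and for ordinary $z$ the function $b_z$ is bounded below on every sublevel set of $\Psi$.

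Let $\Gamma$ be the convex set $\{\Psi\leq\Psi^*+C_1\ep\}$, where $C_1$ is a large absolute constant. For each ordinary $z$, fix a point $z^*\in\Gamma$ with $b_z(z^*)\leq\inf_\Gamma b_z+\ep$. Fix also a coordinate in which $z=0$ and $z^*=(0,1)$; we call it the {\em coordinate at $z$}. Put $\theta(z)=-2b_z(z^*)$.

\begin{lemma}\label{lem:adapted}
Let $z$ be ordinary.
\begin{enumerate}
\item[a)] $\theta(z)\geq I-O(\Delta)$.
\item[b)] In the coordinates at $z$ and at $f(z)$, we have $f=A/B$, where $A(0)=0$, $B(0)=1$, and the coefficients of the polynomials $A$ and $B$ have absolute value at most $e^{O(\Delta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that
\[
\rho(x,\Gamma)=O\big(N(\Psi(x)-\Psi^*+\ep)\big)\qquad(x\in\hh)\ .
\]
Choose $y$ with $\Psi(y)\leq\Psi^*+\ep$. By (\ref{eq:segment}), on the segment $[y,x]$ the function $\Psi$ is within $O(\kappa)$ of a convex piecewise linear function with slopes in $\frac1{2N}\ZZ$. Let $y'$ be the last point at which this function is minimal. Then $y'\in\Gamma$ if $C_1$ is large, and $\Psi(x)-\Psi(y')\geq\rho(y',x)/(2N)-O(\kappa)$. This proves the claim.

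Let $x_1,\dots,x_d$ be the preimages of $f(z)^*$. Since $\cA\Psi\leq\Psi+O(E)$, we have $\sum_i(\Psi(x_i)-\Psi^*)=O(dE)$. By the claim, $\sum_i\rho(x_i,\Gamma)=O(\Delta)$.

If $x\in\Gamma$, the segment $[z^*,x]$ lies in $\Gamma$. So (\ref{eq:segment}) and the choice of $z^*$ give $(z|x)_{z^*}=O(\ep)$. The Gromov product is $1$-Lipschitz in $x$, and therefore
\begin{equation}\label{eq:outside}
\sum_i(z|x_i)_{z^*}=O(\Delta)\ .
\end{equation}

Corollary~\ref{cor:u} with $n=1$ now gives $u_{z^*}(z)\leq O(\Delta)+\frac1du_{f(z)^*}(f(z))$. Taking the maximum over the finite orbit of $z$, we get $u_{z^*}(z)=O(\Delta)$. Since $\theta(z)=\psi(z^*)-2u_{z^*}(z)$, this proves (a).

For (b), let $Z_0$ be a lift of $z$ with $\|Z_0\|_{z^*}=1$. Every $Z$ with $\|Z\|_{z^*}=1$ satisfies
\[
\log\|Z\|_{x_i}\leq\tfrac12\rho(z^*,x_i)=\log\|Z_0\|_{x_i}+(z|x_i)_{z^*}\ .
\]
By (\ref{eq:outside}) and the last assertion of Theorem~\ref{thm:pre},
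\[
\|F(Z)\|_{f(z)^*}\leq e^{O(\Delta)}\|F(Z_0)\|_{f(z)^*}\ .
\]
Write $F$ in the two coordinates and scale it so that $F(0,1)=(0,1)$. Cauchy's estimates then give (b).
\end{proof}

By (b), in these coordinates $f$ has no pole in a disc of radius $e^{-O(\Delta)}$, and
\begin{equation}\label{eq:series}
f(\zeta)=\sum_{n\geq1}a_n\zeta^n\ ,\qquad|a_n|\leq e^{O(n\Delta)}\ .
\end{equation}
The first nonzero $a_n$ is a coefficient of $A$, so its absolute value is at most $e^{O(\Delta)}$. If $z\in f(P)$, then $f^2$ also has an expansion of the form (\ref{eq:series}) in the coordinate at $z$.

\subsection{Close Pairs of Postcritical Points}

Let $S$ be the maximum of $\langle z,z'\rangle_{z^*}$ over distinct $z,z'\in P$ with $z$ ordinary, or $0$ if there is no such pair.

\begin{lemma}\label{lem:close}
We have $S\leq\sum_{\lambda\in\Lambda}\log^+|\lambda-1|^{-1}+O(\Delta)$.
\end{lemma}

\begin{proof}
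We may assume that $S\geq C_2\Delta$ for a large absolute constant $C_2$. Let $z,z'$ realize the maximum, and use the coordinates at $z$ and $f(z)$. Then $0<|z'|\leq e^{-S+O(\kappa)}$.

We first show that $f(z')\neq f(z)$. Suppose instead that $f(z')=0$, and put $q=e^{2\ep}$. The map $f$ has at most $2d$ finite zeros and poles. So for one of the radii $s=q^{2i+1}|z'|$, $0\leq i\leq2d$, none of them has absolute value strictly between $s/q$ and $sq$.

As $C_2$ is large, $f$ has no pole in $\{|\zeta|\leq s\}$. Let $n$ be the number of its zeros there, so that $2\leq n\leq d$. Expanding the logarithmic derivative in partial fractions, we find that on $|\zeta|=s$
\[
\left|\frac{\zeta f'(\zeta)}{f(\zeta)}-n\right|\leq\begin{cases}2d/(q-1)\ , & v\mid\infty\\ 1/q\ , & v\nmid\infty\ .\end{cases}
\]
In both cases the right side is less than $|n|$. By the argument principle, $f'/f$ has exactly one more pole than it has zeros in $\{|\zeta|<s\}$. It has poles at $0$ and $z'$, and so it has a zero $c$ there.

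Thus $c$ is a critical point with $f(c)\neq0$ and $|c|\leq e^{-S+O(\Delta)}$. From $f(c)=f(c)-cf'(c)$ and (\ref{eq:series}) we get $|f(c)|\leq e^{O(\Delta)}|c|^2$. But $f(z)$ and $f(c)$ are distinct points of $P$, and $f(z)$ is ordinary. Hence $S\geq2S-O(\Delta)$, which is a contradiction for large $C_2$.

So $p=f(z)$ and $p'=f(z')$ are distinct, and both are fixed by $f^2$. In the coordinate at $p$ we have $0<|p'|\leq e^{-S+O(\Delta)}$. If $\lambda\in\Lambda$ is the multiplier of $f^2$ at $p$, the equation $f^2(p')=p'$ gives
\[
|\lambda-1|\cdot|p'|\leq e^{O(\Delta)}|p'|^2\ .
\]
Therefore $S\leq\log|\lambda-1|^{-1}+O(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Part (a) follows from (\ref{eq:series}). For the rest, let $z$ be ordinary. Summing (\ref{eq:chordal}) at $y=z^*$ against $\nu\setminus z$ gives
\begin{equation}\label{eq:omega}
g(z,\nu\setminus z)=\sum_{z'\neq z}\nu(z')\langle z,z'\rangle_{z^*}+\chi(z)\theta(z)-\Psi^*+O(\ep)\ .
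\end{equation}
The sum on the right is nonnegative, and it is at most $2S$ if $z\in P$. If $x\notin P$ is preperiodic, then $\chi(x)=1$. So (\ref{eq:omega}) and Lemma~\ref{lem:adapted}(a) give (b).

In (c) we must have $p\in P$, since otherwise $\ell=1$ and $\chi(x)=\chi(p)=1$. As $\chi(x)>0$, both $x$ and $p$ are ordinary. Let $a_\ell$ be the leading coefficient of $f$ in the coordinates at $x$ and $p$. By (\ref{eq:chordal}) and the relation $g(f(\zeta),p)=g(\zeta,f^*p)$,
\[
\log|a_\ell|=\lim_{\zeta\to x}\big(\ell\langle\zeta,x\rangle_{x^*}-\langle f(\zeta),p\rangle_{p^*}\big)=\theta(p)-\ell\,\theta(x)-g(x,f^*p\setminus x)\ .
\]
Since $\log|a_\ell|\leq O(\Delta)$, this bounds $\theta(p)$ from above. Subtracting (\ref{eq:omega}) for $p$ from (\ref{eq:omega}) for $x$, we obtain
\[
g(x,\nu\setminus x)-g(p,\nu\setminus p)\geq\big(\chi(x)-\ell\chi(p)\big)\theta(x)-\chi(p)\,g(x,f^*p\setminus x)-2S-O(\Delta)\ .
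\]
The coefficient $\chi(x)-\ell\chi(p)$ lies between $1/N$ and $1$. Lemmas~\ref{lem:adapted}(a) and~\ref{lem:close} now give (c).
\end{proof}

\section{Global Heights}\label{sect:global}

We now restore the place $v$ to the notation and take $\ep=\ep_v$. The quantity
\[
\cI(f)=\sum_vn_vI_v
\]
is a finite sum, since $I_v=0$ at places of good reduction. It is invariant under conjugation. By (\ref{eq:product}) and the bound $L_v\geq-O(\ep_v)$ of Proposition~\ref{prop:drift},
\begin{equation}\label{eq:sumE}
\sum_vn_vE_v=\hc(f)+O(d)\ .
\end{equation}

\begin{thm}\label{thm:global}
If $f$ is not a flexible Latt\`es map, then $\cI(f)=O\big(d^9(\hc(f)+d)\big)$.
\end{thm}

\begin{proof}
Suppose first that $f^2(c)\neq f^4(c)$ for some critical point $c$. Summing Theorem~\ref{thm:open} and using (\ref{eq:product}) and (\ref{eq:sumE}), we get
\[
\cI(f)\leq2(d^2+d^4)\hat h_f(c)+O\big(d^9(\hc(f)+d)\big)\ .
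\]
Since $\hat h_f(c)\leq\hc(f)$, this is the assertion.

Otherwise Section~\ref{sect:closed} applies. In that case $\hc(f)=0$ and $\sum_vn_v\Delta_v=O(d^5)$. By (\ref{eq:product}), $\sum_vn_vg_v(z,w)=0$ for any two distinct preperiodic points. There are two possibilities.

\smallskip
\noindent{\em Case 1: $\chi(x)\neq\deg_x(f)\chi(f(x))$ for some $x$.} By (\ref{eq:balance}) we can choose $x$ so that the left side is the larger. Theorem~\ref{thm:closed}(a) gives $h(\lambda)=O(d^5)$ for each $\lambda\in\Lambda$. Since $\lambda\neq1$,
\[
\sum_vn_v\log^+|\lambda-1|_v^{-1}=h(\lambda-1)=O(d^5)\ .
\]
The set $\Lambda$ has at most $4d$ elements. When we sum Theorem~\ref{thm:closed}(c) over all places, the three terms involving $g$ vanish. Hence $\cI(f)=O(Nd^6)=O(d^9)$.

\smallskip
\noindent{\em Case 2: $\chi(x)=\deg_x(f)\chi(f(x))$ for all $x$.} We apply Theorem~\ref{thm:closed}(b) with $y=y_0$ at every place. For $p\in P$ we have $\sum_vn_vb_{p,v}(y_0)=h(p)+O(1)$, so
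\begin{equation}\label{eq:byP}
\cI(f)\leq2\max_{p\in P}h(p)+O(d^5)\ .
\end{equation}

A point $p\in P$ with $\chi(p)>0$ has an iterated preimage outside $P$, since $\#f^{-r}(p)$ is unbounded. Hence $1/\chi(p)$ is an integer, and it is at least $2$ because $\nu(p)>0$. So every point of $P$ has $\nu$-mass at least $\frac12$, and $\#P\leq4$. If $\#P\leq3$, we conjugate so that $P\subseteq\{0,1,\infty\}$, and (\ref{eq:byP}) finishes the proof.

If $\#P=4$, we conjugate so that $P=\{0,1,\infty,t\}$. Now $\chi=\frac12$ on $P$, and the hypothesis says that $f$ is a self-covering of the orbifold with four points of order two at $P$. Such a map lifts to a map $z\mapsto\alpha z+\beta$, with $|\alpha|^2=d$, of the elliptic curve branched over $P$ \cite[\S9]{DH}.

Since $f$ is not a flexible Latt\`es map, $\alpha\notin\ZZ$. So the curve has complex multiplication by an order whose discriminant has absolute value at most $4d$. Its $j$-invariant is then an algebraic integer, all of whose conjugates are $O(e^{2\pi\sqrt d})$. The relation $256(t^2-t+1)^3=j\,t^2(t-1)^2$ gives $h(t)=O(\sqrt d)$, and (\ref{eq:byP}) again finishes the proof.
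\end{proof}

It remains to pass from $\cI(f)$ to the height of the coefficients.

\begin{lemma}\label{lem:naive}
If $0,1,\infty$ are preperiodic for $f$, then $h(f)=O(d^2\,\cI(f))$.
\end{lemma}

\begin{proof}
Fix a place and a point $y=(a,s)$. In the sums below, $\{z,z'\}$ runs over the three pairs from $\{0,1,\infty\}$. By (\ref{eq:coords}),
\[
\sum\langle z,z'\rangle_y=\log\frac{\|(a,s)\|^2\,\|(a-1,s)\|^2}{s^3}\geq\rho(y_0,y)-O(\kappa)\ .
\]
Indeed, both norms in the numerator are at least $s$, and the larger is at least $e^{-O(\kappa)}\|(1,a,s)\|$.

By (\ref{eq:green}) and Proposition~\ref{prop:energy}(c), $\langle z,z'\rangle_y\leq g(z,z')+O(d\,\psi(y))$. As $\psi$ is $1$-Lipschitz, taking the infimum over $y$ gives
\[
\psi(y_0)\leq\sum g(z,z')+O(dI)\ .
\]
Now sum over all places, using (\ref{eq:product}) and Proposition~\ref{prop:energy}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
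By Proposition~\ref{prop:energy}(a), $\hat h_R(f)\leq\frac{3d}2\cI(f)$. Combine this and Lemma~\ref{lem:naive} with Theorem~\ref{thm:global}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weil}]
The first inequality follows from $m_v(f)\leq\log\|F\|_v+O(\kappa\log d)$. Proposition~\ref{prop:energy}(a) gives $d\,\cI(f)\leq24(\hat h_R(f)+d/2)$, so the second follows from Lemma~\ref{lem:naive}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pcf}]
The first assertion is the case $\hc(f)=0$ of Theorem~\ref{thm:main}.

For the second, let $f$ be defined over a field of degree at most $D$. By the holomorphic index formula, $f$ has a fixed point $z$ that is not superattracting. The set $f^{-2}(z)$ then contains at least three points, all preperiodic. Moving three of them to $0,1,\infty$ gives a conjugate of height $O(d^{12})$, defined over a field of degree $D'\leq d^{O(1)}D$.

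There are at most $\exp(O(D'^2(H+1)))$ algebraic numbers of degree at most $D'$ and height at most $H$. Applying this to the ratios of the $2d+2$ coefficients gives the count.
\end{proof}

\end{document}
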